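\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Goodwillie calculus and the Adams spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\mb}{\mathbf}
\newcommand{\bb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\iy}{\infty}
\newcommand{\ot}{\otimes}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Mack}{\mathbf{Mack}}
\newcommand{\Fs}{\mathcal{F}_{\mathrm{surj}}}
\newcommand{\bS}{\overline{S}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\AF}{AF}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
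\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{dfn}[subsection]{Definition}
\newtheorem{rec}[subsection]{Recollection}
\newtheorem{rem}[subsection]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We show that two maps of finite spectra become homotopic under every $n$-excisive functor to chain complexes over $\bb F_p$ if and only if their difference has Adams filtration greater than $\log_p n$. The Adams differentials on the zero line have a similar description. It follows that a finite spectrum is determined $p$-adically by a sequence of Mackey functors on finite sets and surjections with values in chain complexes. These results come from an unstable splitting theorem, which extends Jennings' theorem on dimension subgroups from the fundamental group to all homotopy groups. We also compute the $p$-adic limit of the Taylor tower of $\Si^\iy\Om^\iy$ at every spectrum of finite type, connective or not, and determine exactly when the tower converges at such a spectrum.
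\end{abstract}

\section{Introduction}

The aim of this paper is to find out how much homotopy theory can be seen by polynomial functors, in the sense of Goodwillie \cite{Goo03}, that take values in chain complexes. Fix a prime $p$, put $k=\bb F_p$, and let $\D$ be the derived $\iy$-category of $k$. Linear functors from finite spectra to $\D$ see mod $p$ homology and nothing else. We'll show that the $n$-excisive ones see precisely the maps of Adams filtration at most $\log_p n$.

The question is of interest because these functors are objects of algebra. For a presentable stable $\iy$-category $\mb E$, Glasman \cite{Gla16} constructs an equivalence
\[ \Fun^{n-exc}(\Sp^\omega,\mb E)\simeq \Mack(\Fs^{\leq n},\mb E) \]
with Mackey functors on the category of sets of cardinality at most $n$ and surjections. When $\mb E=\D$, the right hand side is made entirely of chain complexes and groupoids of spans of finite sets. Each finite spectrum $X$ determines an object of it, namely
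\[ N_nX=P_n\big(W\mapsto k\ot\Si^\iy_+\Om^\iy(X\ot W)\big). \]
This is a linearized form of the norm discussed in the introduction of \cite{Gla16}. Its first derivative is $k\ot X$. Our main theorem says what else it remembers.

\begin{thm}[\ref{thm:main}]\label{thm:A}
Let $X$ and $Y$ be finite spectra and let $p^s\leq n<p^{s+1}$.
\begin{enumerate}
\item Two maps $f,g:X\to Y$ induce homotopic maps $N_nX\to N_nY$ if and only if $Ff\simeq Fg$ for every $n$-excisive $F:\Sp^\omega\to\D$, if and only if $f-g$ has Adams filtration greater than $s$.
\item A homomorphism $H_*X\to H_*Y$ is induced on first derivatives by a map $N_nX\to N_nY$ if and only if it is a cycle for the Adams differentials $d_1,\dots,d_s$.
\item We have $N_mX\simeq N_mY$ for all $m$ if and only if $X^\wedge_p\simeq Y^\wedge_p$.
\end{enumerate}
\end{thm}

Thus Mackey functors with values in $\D$ give complete $p$-adic invariants both of finite spectra and of the maps between them. In (3), the equivalences are not required to be compatible with one another or with any multiplicative structure.

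For $X=Y=\bb S$, part (1) is a fact about binomial coefficients: modulo $p$, the functions $\binom xj$ with $j\leq n$ determine, and are determined by, the residue of $x$ modulo $p^{s+1}$. In general the Adams filtration $\AF$ takes the place of the $p$-adic valuation. The analogy extends to the Lipschitz estimate for integer-valued polynomials. We prove in Corollary \ref{cor:lip} that any $m$-excisive functor $F$ between stable $\iy$-categories satisfies
\[ \AF(Ff-Fg)\geq \AF(f-g)-\lfloor\log_p m\rfloor. \]

Theorem \ref{thm:A} is obtained by stabilizing a theorem about spaces. If $X$ is a connected pointed space, the lower $p$-central series of its Kan loop group induces a filtration $\Ga_\bullet$ on the homotopy groups of $X$ \cite{Rec66}, and more generally on each group $[\Si K,X]$.

\begin{thm}[\ref{thm:unstable}]\label{thm:B}
Let $K$ be a finite pointed complex and $X$ any connected pointed space. Two maps $f,g:\Si K\to X$ become homotopic under every $n$-excisive functor from pointed spaces to $\D$ if and only if $fg^{-1}\in\Ga_{n+1}[\Si K,X]$.
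\end{thm}

For $K=S^0$, this amounts to Jennings' theorem \cite{Jen41, Laz54} that the mod $p$ dimension subgroups of a group form its lower $p$-central series.

By the Yoneda lemma, Theorem \ref{thm:A} is a statement about $P_n(\Si^\iy\Om^\iy)$, the functor which is the subject of the question of Hopkins and Lurie recorded in \cite{Gla16}. We have to evaluate it on the mapping spectrum $\map(X,Y)$, which is usually not connective. Polynomial functors continue uniquely to nonconnective spectra \cite[\S4]{Gla16}, but connectivity estimates don't tell us what the continuation computes. Theorem \ref{thm:A} addresses this at each finite stage of the tower, and our last theorem does so in the limit.

\begin{thm}[\ref{thm:conv}, \ref{cor:integral}]\label{thm:C}
Let $Z$ be a bounded below spectrum with finitely generated homotopy groups. After $p$-completion, there is a natural equivalence
\[ \lim_n P_n(\Si^\iy_+\Om^\iy)(Z)\simeq \lim_m \Si^\iy_+\Om^\iy(Z/p^m). \]
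Before completion, the tower converges to $\Si^\iy_+\Om^\iy Z$ if and only if $\pi_0Z=0$ and $\pi_iZ$ is finite for all $i<0$.
\end{thm}

Here is how the argument is arranged. Section \ref{sec:filt} recalls the structure of the group algebra of a filtered group. Section \ref{sec:double} shows that truncated symmetric powers preserve the property of having no homology in positive degrees. Section \ref{sec:split} combines these to prove the key result: for any filtered simplicial group $G$, the filtered group algebra of $\Map_*(K,G)$ splits off a cosimplicial model for it. The reason is that the model is built from the group algebra by attaching cells of nonpositive dimension. In Section \ref{sec:calc}, we recognize the cosimplicial model as a Taylor tower, deduce Theorem \ref{thm:B}, and stabilize. Section \ref{sec:conv}, which can be read independently, proves Theorem \ref{thm:C}. The conclusions about Mackey functors are drawn in Section \ref{sec:synth}.

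Several earlier results lie close to ours. The exponential relationship between the Adams and Goodwillie filtrations was discovered by Kuhn \cite{Kuh18}. He showed, for connective $Z$ and for many homology theories, that a class of Adams filtration $s$ has Hurewicz image in filtration at least $p^s$ in the homology of $\Om^\iy Z$. This is the connective case of one implication in Theorem \ref{thm:A}(1), and our main contribution is the converse. Kuhn and McCarty \cite{KM13} study the mod $2$ homology spectral sequence of the tower of $\Si^\iy\Om^\iy$, and their formula for its first differential contains the case $p=n=2$ of Theorem \ref{thm:A}(2).

Podkorytov has studied homotopy invariants of finite order, defined using cartesian powers of the graph of a map. He proves that they separate maps from finite complexes to nilpotent spaces of finite type \cite{Pod16}, and that in the stable range their order is governed by the integral lower central series \cite{Pod11}. The idea that this series measures polynomial degree is therefore already present in his work. His invariants are functions on homotopy classes, which are not required to extend to cocycles on a stage of the Taylor tower. Our splitting theorem produces such cocycles in the optimal degree, and does so outside the stable range as well.

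The comparison of the stable lower $p$-central series with the Adams spectral sequence is due to Bousfield, Curtis, Kan, Quillen, Rector and Schlesinger \cite{six}, and we use it as an input. Theorem \ref{thm:C} rests on Dwyer's convergence theorem \cite{Dwy74}, in the same way as the convergence results of Bousfield \cite{Bou87} and Shipley \cite{Shi96} for cosimplicial spaces. Glasman's equivalence has been developed in other directions in \cite{ABHS}, which classifies the thick ideals of compact $n$-excisive functors, and in \cite{BHK}, which treats functors of several variables and an analogue of the Segal conjecture.

We close with conventions. Categories are $\iy$-categories, $\Map$ is a mapping space and $\map$ is a mapping spectrum. Homology has coefficients in $k$. For a space or simplicial set $W$ we write $k[W]\in\D$ for its chains; for a simplicial group this is the simplicial group algebra. An object of $\D$ is \emph{$c$-connective} if its homology lies in degrees $\geq c$, and \emph{coconnective} if its homology lies in degrees $\leq 0$. Let $\bar k$ be the fiber of $\bb S\to k$ and put $Z_s=\bar k^{\ot s}\ot Z$. A class $\alpha\in\pi_0Z$ has $\AF(\alpha)\geq s$ if it lifts to $Z_s$, and a class in $H_0Z=\pi_0(Z/Z_1)$ is a cycle for $d_1,\dots,d_s$ if it lifts to $\pi_0(Z/Z_{s+1})$. The Adams filtration of a morphism in a stable category is its filtration in $\pi_0$ of the mapping spectrum. For finite spectra this is the usual notion.

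\section{Filtered groups and their group algebras}\label{sec:filt}

The contents of this section go back to Jennings \cite{Jen41}, Lazard \cite{Laz54} and Quillen \cite{Qui68}. We'll need them for arbitrary filtrations and for pairs of groups, so we give the short proofs.

\begin{dfn}\label{dfn:filt}
A \emph{filtered group} is a group $G$ with subgroups $G=\Ga_1G\supseteq\Ga_2G\supseteq\cdots$ such that $[\Ga_iG,\Ga_jG]\subseteq\Ga_{i+j}G$, and $g^p\in\Ga_{pi}G$ for $g\in\Ga_iG$. The quotients $\mf g_i=\Ga_iG/\Ga_{i+1}G$ are $k$-vector spaces. We put $\mf g=\bigoplus_i\mf g_i$, with $\mf g_i$ in \emph{weight} $i$, and use the corresponding Gothic letter for other groups.

Let $J^0=k[G]$, and for $n\geq1$ let $J^n=J^nk[G]$ be the span of the products
\[ (g_1-1)\cdots(g_l-1),\qquad g_a\in\Ga_{w_a}G,\quad w_1+\dots+w_l\geq n. \]
This is a multiplicative filtration by ideals. We write $u^w(G)=J^w/J^{w+1}$ and $u(G)=\bigoplus_wu^w(G)$.
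\end{dfn}

The assignment $g\mapsto g-1$ defines a linear map $\mf g\to u(G)$ whose image generates the algebra. Filter $u(G)$ by \emph{length}, the $l$th stage being spanned by products of at most $l$ elements of this image. In weight $w$, the filtration ends at length $w$. The identities
\[ gh-hg=(ghg^{-1}h^{-1}-1)hg,\qquad (g-1)^p=g^p-1 \]
show that commutators and $p$th powers of homogeneous generators have length one. So if
\[ \bS(V)=\bigoplus_j\bS^j(V)=\mathrm{Sym}(V)/(v^p : v\in V) \]
denotes the truncated symmetric algebra, we have a natural surjection from $\bS(\mf g)$ to the associated graded of the length filtration.

\begin{lem}\label{lem:pbw}
This surjection is an isomorphism.
\end{lem}
\begin{proof}
Dividing $G$ by $\Ga_{n+1}G$ changes neither side in weights $\leq n$, so we may suppose that $\Ga_{n+1}G=1$. Then $G$ is nilpotent of $p$-power exponent, and so it is a directed union of finite $p$-groups, to which we give the induced filtrations. Both sides commute with such unions, and we may suppose that $G$ is finite. Now the augmentation ideal $I$ is nilpotent and $J^{nr}\subseteq I^r$. Hence $u(G)$ has dimension $|G|=p^{\dim\mf g}$, which is also the dimension of $\bS(\mf g)$.
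\end{proof}

In particular $\mf g\to u(G)$ is injective, so that
\begin{equation}\label{eq:dim}
g-1\in J^n\iff g\in\Ga_nG.
\end{equation}

\begin{cor}\label{cor:pair}
Let $M$ be a filtered group and $H$ a subgroup with the induced filtration. Choose a totally ordered family of elements $m_\lambda\in\Ga_{w_\lambda}M$ whose classes form a basis of $\mf m/\mf h$. Let $b$ run over the ordered monomials $\prod(m_\lambda-1)^{e_\lambda}$ with $0\leq e_\lambda<p$, and put $w(b)=\sum e_\lambda w_\lambda$. Then:
\begin{enumerate}
\item $u(M)$ is a free left $u(H)$-module on the classes of the $b$, and
\[ k[M]/J^{n+1}=\bigoplus_{w(b)\leq n}\big(k[H]/J^{n+1-w(b)}\big)\,b. \]
\item The length filtration on $k\ot_{u(H)}u(M)$ has associated graded $\bS(\mf m/\mf h)$, naturally in the pair $(M,H)$.
\end{enumerate}
\end{cor}
\begin{proof}
Place a homogeneous basis of $\mf h$ before the classes of the $m_\lambda$ to get an ordered basis of $\mf m$. By Lemma \ref{lem:pbw}, the ordered monomials in it with exponents less than $p$ form a basis of $u(M)$ adapted to the length filtration, and those involving only $\mf h$ form a basis of $u(H)$. This gives (1). It also shows that the natural surjection from $\bS(\mf m)/(\mf h)=\bS(\mf m/\mf h)$ to the associated graded in (2) carries a basis to a basis.
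\end{proof}

\section{Truncated symmetric powers of double complexes}\label{sec:double}

Extended powers do not preserve coconnectivity. This section shows that derived truncated symmetric powers do. The result can be extracted from Illusie's theory of derived functors of complexes \cite[I.4]{Ill71}, but we'll prove it directly.

Let $V$ be a cosimplicial simplicial vector space. Normalizing in both directions identifies it with a double complex $(V^r_t)_{r,t\geq0}$, with a differential $\delta$ raising $r$ and a differential $\partial$ lowering $t$. We say that $V$ has \emph{width} $\leq d$ if $V^r_t=0$ for $r>d$. In that case $\Tot V=\Tot_dV$ is a finite limit in $\D$, and it is the total complex with $V^r_t$ in degree $t-r$.

Normalization is exact, and widths are subadditive under degreewise tensor products. Since $\bS^j(V)$, formed degreewise, is a quotient of $V^{\ot j}$, it has width $\leq jd$.

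\begin{prop}\label{prop:coconn}
If $V$ has finite width and $\Tot V$ is coconnective, then $\Tot\bS^j(V)$ is coconnective for every $j$.
\end{prop}
\begin{proof}
Call a map between objects of finite width \emph{elementary} if it is a quasi-isomorphism for each fixed $r$, or if it is a quasi-isomorphism for each fixed $t$. We are working over a field, so an elementary map is a simplicial homotopy equivalence in each cosimplicial degree, or a cosimplicial homotopy equivalence in each simplicial degree. Any functor applied degreewise preserves these properties. Thus $\Tot\bS^j(-)$ takes elementary maps to equivalences.

If $V$ is concentrated in $t=0$, then so is $\bS^j(V)$, and the conclusion is clear. It's therefore enough to connect $V$ to such an object by a zigzag of elementary maps. We do so by induction on the width $d$. For $d=0$ we use $V\to H_0V$.

Suppose that $d>0$, and let
\[ W=V^d_0/(\delta V^{d-1}_0+\partial V^d_1), \]
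regarded as a double complex in position $(d,0)$. No differential leaves this position, so a linear section of $V^d_0\to W$ gives a decomposition $V=W\oplus U$ of double complexes, in which $U^d_0=\delta U^{d-1}_0+\partial U^d_1$. It suffices to treat $U$.

Choose an acyclic nonnegatively graded chain complex with a map to the column $U^d_*$ which is surjective in positive degrees. In degree zero, its image is $\partial U^d_1$. Add this complex to column $d-1$, using the chosen map as $\delta$. We obtain an elementary map $U\to U'$, and in $U'$ the differential $\delta$ maps onto column $d$. Let $U''\subseteq U'$ be obtained by replacing column $d-1$ by the kernel of $\delta$, and column $d$ by zero. Then $U''\to U'$ is elementary, $U''$ has width $\leq d-1$, and $\Tot U''\simeq\Tot U$ is coconnective. This completes the induction.
\end{proof}

\section{A splitting theorem for mapping groups}\label{sec:split}

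Throughout this section, $G$ is a simplicial object in filtered groups, and $K$ is a finite ordered simplicial complex of dimension $d$ with a base vertex $*$. For any pointed simplicial set $K'$, the simplicial group $\Map_*(K',G)$ is filtered by the subgroups $\Map_*(K',\Ga_iG)$.

The complex $K$ is the pointed homotopy colimit of its subcomplexes $\sigma\cup *$, where $\sigma$ runs over the poset of closed simplices. So it is the realization of the simplicial object
\[ K_r=\bigvee_{\sigma_0\subseteq\dots\subseteq\sigma_r}(\sigma_0\cup *). \]
Each $K_r$ is weakly equivalent to a finite pointed set, and surjects onto $K$. Put
\[ H=\Map_*(K,G),\qquad M^r=\Map_*(K_r,G). \]
Then $M^\bullet$ is a cosimplicial filtered simplicial group, $H\simeq\Tot M^\bullet$ as a space, and $H$ is a subgroup of each $M^r$ with the induced filtration.

\begin{dfn}
We define two towers in $\D$ by
\[ B_n(K,G)=k[H]/J^{n+1},\qquad C_n(K,G)=\Tot\big(k[M^\bullet]/J^{n+1}\big). \]
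The inclusions $H\subseteq M^r$ give maps $k[H]\to B_n\to C_n$.
\end{dfn}

For $V\in\D$, write $V^K$ for the reduced cochains of $K$ with coefficients in $V$. If $V$ is a simplicial vector space, then $\Map_*(K,V)\simeq\tau_{\geq0}(V^K)$.

\begin{lem}\label{lem:linear}
The object $\mf m_i^\bullet$ has width $\leq d$, and $\Tot\mf m_i^\bullet\simeq\mf g_i^K$. The map $\mf h_i\to\mf g_i^K$ is bijective on $H_t$ for $t>0$ and injective on $H_0$. Consequently $\Tot(\mf m_i^\bullet/\mf h_i)$ is coconnective.
\end{lem}
\begin{proof}
A surjection of simplicial groups is a Kan fibration, and remains a Kan fibration after applying $\Map_*(K',-)$. The image of
\[ \Map_*(K',\Ga_iG)\to\Map_*(K',\mf g_i) \]
is therefore a union of components. When $K'=K_r$ this map is onto on $\pi_0$, so $\mf m_i^r=\Map_*(K_r,\mf g_i)$. The normalization of this cosimplicial object is the product over strictly increasing chains of simplices, which vanishes for $r>d$. Since $\mf g_i^{K_r}$ is connective, we have $\mf m_i^r\simeq\mf g_i^{K_r}$, and the totalization is $\mf g_i^K$. Taking $K'=K$ shows that $\mf h_i$ is a union of components of $\tau_{\geq0}(\mf g_i^K)$, which gives the remaining claims.
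\end{proof}

By Lemma \ref{lem:pbw}, it follows that $u^w(M^\bullet)$ has width $\leq wd$. We can now prove the main result of this section.

\begin{thm}\label{thm:split}
The map of towers $\{B_n(K,G)\}\to\{C_n(K,G)\}$ admits a retraction.
\end{thm}
\begin{proof}
We work in the category of filtered objects $F^0\leftarrow F^1\leftarrow\cdots$ of $\D$, with the Day convolution product. Let $R$ be the algebra $k[H]$, filtered by $J$. Let $T$ be the left $R$-module with $F^aT=\Tot J^ak[M^\bullet]$, so that $F^0T/F^{n+1}T=C_n$. Let $Q$ be the cofiber of $R\to T$, and put $\overline Q=k\ot_RQ$.

We first claim that every $\gr^w\overline Q$ is coconnective. The functor $\gr$ is symmetric monoidal and preserves colimits, so $\gr\overline Q$ is the part of positive weight in the derived tensor product
\[ k\ot_{u(H)}\Tot u(M^\bullet). \]
Because $u^0(H)=k$, the normalized bar construction computing this has finitely many stages in each weight. Each $u^w(M^\bullet)$ has finite width, so we may exchange the tensor product with the totalization. By Corollary \ref{cor:pair}(1), $u(M^r)$ is free over $u(H)$ in each simplicial degree, and so $k\ot_{u(H)}u(M^r)$ can be computed degreewise without deriving. By Corollary \ref{cor:pair}(2), the weight $w$ part of $k\ot_{u(H)}u(M^\bullet)$ has a finite filtration whose quotients are direct summands of the objects
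\[ \bS^j\Big(\bigoplus_{i\leq w}\mf m_i^\bullet/\mf h_i\Big). \]
These have coconnective totalizations by Lemma \ref{lem:linear} and Proposition \ref{prop:coconn}, and the claim follows.

Now let $R_n$ be the filtered $R$-module $k[H]/J^{n+1}$ and let $\widehat R=\lim_nR_n$. Then $F^0\widehat R/F^{n+1}\widehat R=B_n$, so it suffices to extend the map $R\to\widehat R$ over $T$. The obstruction lies in $\pi_{-1}\map_R(Q,\widehat R)$.

The fiber $U_n$ of $R_n\to R_{n-1}$ has $F^aU_n=u^n(H)$ for $a\leq n$ and $F^aU_n=0$ for $a>n$, and $R$ acts on it through the augmentation. Hence
\[ \map_R(Q,U_n)\simeq\map_{\D}\big(F^0\overline Q/F^{n+1}\overline Q,\ u^n(H)\big). \]
The source on the right is coconnective by the claim, and the target is connective. As $k$ is a field, this mapping spectrum is connective. So the spectra $\map_R(Q,R_n)$ are connective, and the maps between them are surjective on $\pi_0$. By the Milnor sequence their limit is connective, and the obstruction vanishes.
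\end{proof}

We'll use the theorem in degrees $0$ and $1$. Note that $C_1\simeq k\oplus\mf g_1^K$. For $n\geq1$, let $\ell:C_n\to\mf g_1^K$ be the resulting projection. Filter the group $\pi=[K,G]$ by the images of the groups $[K,\Ga_iG]$.

\begin{cor}\label{cor:low}
Let $n\geq1$.
\begin{enumerate}
\item The kernel of $k[\pi]\to H_0C_n$ is $J^{n+1}k[\pi]$.
\item The subspace $\ell(H_0C_n)\subseteq[K,\mf g_1]$ contains the image of $[K,G/\Ga_{n+1}G]$.
\item The subspace $\ell(H_1C_n)\subseteq[\Si K,\mf g_1]$ is contained in the image of $[\Si K,G/\Ga_{n+1}G]$.
\end{enumerate}
\end{cor}
\begin{proof}
The group $H_0B_n$ is the quotient of $k[\pi]$ by the image of the vertices of $J^{n+1}k[H]$, and this image is $J^{n+1}k[\pi]$. So (1) follows from Theorem \ref{thm:split}.

As in Lemma \ref{lem:linear}, we have $M^r/\Ga_{n+1}M^r=\Map_*(K_r,G/\Ga_{n+1}G)$. Thus $C_n$ depends only on $G/\Ga_{n+1}G$, and for the rest of the proof we may assume that $\Ga_{n+1}G=1$. Part (2) is then immediate from the map $k[\pi]\to H_0C_n$.

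For (3), the map $B_1\to C_1$ is an isomorphism on $H_1$ by Lemma \ref{lem:linear}. The retraction therefore identifies $\ell(H_1C_n)$ with the image of $H_1B_n\to H_1B_1=\pi_1\mf h_1$. We must show that every element of this image comes from $\pi_1H$.

Let $H'$ be the identity component of $H$, with the induced filtration. Then $\mf h/\mf h'$ is the constant simplicial vector space $\gr\pi$. We may thus apply Corollary \ref{cor:pair}(1) to $H'\subseteq H$ in all simplicial degrees at once, using degeneracies of vertices for the $m_\lambda$. This gives decompositions of simplicial vector spaces
\[ B_n=\bigoplus_b\big(k[H']/J^{n+1-w(b)}\big)\,b, \]
compatible as $n$ varies. In $B_1$ the summands with $b\neq1$ are constant, so they have no $H_1$. The image we are studying is therefore that of $H_1(k[H']/J^{n+1})$.

Let $\Phi\subseteq H'$ be generated in each degree by commutators and $p$th powers, and let $V=H'/\Phi$. The linear map $k[H']\to V$ kills the square of the augmentation ideal, which contains $J^{n+1}$ because $\Ga_{n+1}H'=1$. So our image is contained in that of $\pi_1V\to\pi_1\mf h_1$. Finally, $\Phi$ is connected because $H'$ is, and so $\pi_1H'\to\pi_1V$ is surjective.
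\end{proof}

\section{Calculus and the lower central series}\label{sec:calc}

From here on we use the basic formalism of functor calculus as in \cite{Goo03} and \cite[\S6.1]{HA}. Recall that for functors with values in spectra or in $\D$, the construction $P_n$ commutes with colimits. It also commutes with precomposition by functors preserving finite colimits and the final object.

Let $\mb C$ be a category with finite colimits and a final object. We'll call an element $\sum a_i[f_i]\in k[\pi_0\Map(W,X)]$ \emph{$n$-null} if $\sum a_iF(f_i):FW\to FX$ is nullhomotopic for every $n$-excisive $F:\mb C\to\D$.

\begin{lem}\label{lem:yoneda}
The $n$-null elements form the kernel of
\[ k[\pi_0\Map(W,X)]\to H_0\big(P_nk[\Map(W,-)]\big)(X). \]
\end{lem}
\begin{proof}
If $F$ is $n$-excisive, then so is $\map_{\D}(FW,F-)$, and the natural map to it from $k[\Map(W,-)]$ factors through $P_n$. Conversely, take $F=P_nk[\Map(W,-)]$ and apply $\sum a_iF(f_i)$ to the class of the identity of $W$.
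\end{proof}

Model connected pointed spaces by reduced simplicial sets, and let $GX\simeq\Om X$ be the Kan loop group, which is free in each degree. Give it the \emph{lower $p$-central series}, the smallest filtration satisfying Definition \ref{dfn:filt}. The subgroups $\{g : g-1\in I^i\}$, where $I$ is the augmentation ideal, also satisfy that definition. It follows that $J^n=I^n$.

The next proposition gives a group-theoretic model for the homology of the tower studied by Arone \cite{Aro99}.

\begin{prop}\label{prop:model}
On connected pointed spaces $X$, the maps
\[ k[\Map_*(\Si K,X)]\simeq k[\Map_*(K,GX)]\to C_n(K,GX) \]
exhibit $\{C_n(K,GX)\}$ as the Taylor tower of the source.
\end{prop}
\begin{proof}
Write $G=GX$ and $L_r=\pi_0K_r$. Then $L$ is a finite pointed simplicial set of dimension $\leq d$. The group $\Map_*(L_r,G)$ is a finite power of $G$, and its map to $M^r$ is a weak equivalence on every $\Ga_i$. By Lemma \ref{lem:pbw}, this map induces equivalences on every $u^w$ and every $k[-]/J^{n+1}$.

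Suppose that $X$ is $c$-connected. Since $G$ is degreewise free, the augmentation ideal $I$ is degreewise a free $k[G]$-module, and $I^w$ is the $w$-fold derived tensor power of $I$ over $k[G]$. In particular $I^w$ is $wc$-connective, and $u(G)$ is the tensor algebra on
\[ \mf g_1\simeq\Si^{-1}k\ot\Si^\iy X. \]
For a finite power $G^m$, the filtered algebra $k[G^m]$ is $k[G]^{\ot m}$ with the tensor product filtration. It follows that $J^wk[M^r]$ is $wc$-connective, and that $u^w(M^r)$ is naturally equivalent to a finite sum of copies of $\mf g_1^{\ot w}$.

The fiber of $C_w\to C_{w-1}$ is $\Tot_{wd}u^w(M^\bullet)$. By the previous paragraph, it is a $w$-excisive functor of $X$, and its value is $w(c-d)$-connective. Thus $C_n$ is $n$-excisive. Moreover, when $c>d$ we have $\Tot k[M^\bullet]\simeq\lim_nC_n$, and the fiber of the map from this limit to $C_n$ is $(n+1)(c-d)$-connective.

The convergence theorem for the Anderson spectral sequence \cite{And72}, \cite[\S\S3--4]{Bou87} says that
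\[ k[\Tot\Map_*(L_\bullet,W)]\to\Tot k[\Map_*(L_\bullet,W)] \]
is an equivalence if $W$ is $(d+1)$-connected. Taking $W=G$, we find that $k[H]\simeq\Tot k[M^\bullet]$ for $c\geq d+2$. So $k[H]$ and $C_n$ agree to order $n$, and the map between them is a $P_n$-equivalence by \cite[Proposition 1.6]{Goo03}.
\end{proof}

\begin{thm}\label{thm:unstable}
Let $X$ be a connected pointed space and $K$ a finite pointed complex. The tower $\{k[\Map_*(K,GX)]/J^{n+1}\}$ is a retract of the Taylor tower of $k[\Map_*(\Si K,-)]$ at $X$. If $\pi=[\Si K,X]$ is filtered by the images of the groups $[K,\Ga_iGX]$, then the $n$-null elements of $k[\pi]$ form the ideal $J^{n+1}k[\pi]$. In particular, $[f]-[g]$ is $n$-null if and only if $fg^{-1}\in\Ga_{n+1}\pi$.
\end{thm}
\begin{proof}
Combine Proposition \ref{prop:model} with Theorem \ref{thm:split}, Corollary \ref{cor:low}(1), Lemma \ref{lem:yoneda} and \eqref{eq:dim}.
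\end{proof}

To pass to spectra, we need the following classical theorem.

\begin{rec}[\cite{six}]\label{rec:six}
Let $T$ be a finite pointed complex. As $j$ varies, the simplicial groups $\Ga_iG\Si^jT$ form a spectrum $\Ga_iT$, with
\[ \pi_a\Ga_iT=\colim_j\pi_{a+j-1}\Ga_iG\Si^jT. \]
The map $\Ga_1T\to\Ga_1T/\Ga_2T$ is the Hurewicz map $\Si^\iy T\to k\ot\Si^\iy T$. The quotient $\Ga_iT/\Ga_{i+1}T$ is contractible unless $i$ is a power of $p$, and
\[ \cdots\to\Ga_{p^2}T\to\Ga_pT\to\Ga_1T \]
is a mod $p$ Adams resolution of $\Si^\iy T$.
\end{rec}

Write $E=\Si^\iy_+\Om^\iy$, $E_n=P_nE$ and $A_n=k\ot E_n$. Thus $A_n$ is the $n$-excisive approximation of $Z\mapsto k[\Om^\iy Z]$, and $A_1(Z)\simeq k\oplus(k\ot Z)$.

\begin{thm}\label{thm:stable}
Let $Z$ be any spectrum, and let $p^s\leq n<p^{s+1}$.
\begin{enumerate}
\item The kernel of $k[\pi_0Z]\to H_0A_n(Z)$ is spanned by the products
\[ ([\alpha_1]-[0])\cdots([\alpha_l]-[0])\quad\text{with}\quad p^{\AF(\alpha_1)}+\dots+p^{\AF(\alpha_l)}>n. \]
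It contains $[\alpha]-[\beta]$ if and only if $\AF(\alpha-\beta)>s$.
\item The image of $H_0A_n(Z)\to H_0Z$ consists of the cycles for $d_1,\dots,d_s$.
\end{enumerate}
\end{thm}
\begin{proof}
All of the constructions involved commute with filtered colimits, so we may take $Z=\Si^{-a}\Si^\iy T$ for a finite pointed complex $T$. We have $\Om^\iy Z=\colim_j\Om^{a+j}\Si^jT$. Applying $P_n$ in the variable $T$ and using Proposition \ref{prop:model}, we get equivalences of towers
\[ A_n(Z)\simeq\colim_jC_n(S^{a+j-1},G\Si^jT),\qquad A_n(\Si Z)\simeq\colim_jC_n(S^{a+j-2},G\Si^jT). \]

By Corollary \ref{cor:low}(1), the kernel in (1) is the union of the images of the ideals $J^{n+1}k[\pi_{a+j}\Si^jT]$. This is the ideal $J^{n+1}k[\pi_0Z]$ for the filtration of $\pi_0Z$ by the images of the groups $\pi_a\Ga_iT$. By Recollection \ref{rec:six}, that filtration is
\[ \Ga_i\pi_0Z=\{\alpha : p^{\AF(\alpha)}\geq i\}. \]
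This proves the first sentence of (1), and \eqref{eq:dim} gives the second.

For (2), note that $\Ga_{n+1}T\simeq\Ga_{p^{s+1}}T$. Any Adams resolution may be used to decide whether a class $z\in H_0Z$ is a cycle for $d_1,\dots,d_s$. So $z$ is such a cycle if and only if it comes from
\[ \pi_{a+j-1}\big(G\Si^jT/\Ga_{n+1}G\Si^jT\big) \]
for some $j$. If it does, then it lifts to $H_0A_n(Z)$ by Corollary \ref{cor:low}(2).

Conversely, suppose that $z$ lifts to $H_0A_n(Z)$. Split off the constant term, writing $A_n=k\oplus\overline A_n$. The assembly maps $\Si\overline A_n(Z)\to\overline A_n(\Si Z)$ form a map of towers which is an equivalence for $n=1$. So the suspension of $z$ lifts to $H_1A_n(\Si Z)$, and hence to $H_1C_n(S^{a+j-2},G\Si^jT)$ for some $j$. Corollary \ref{cor:low}(3) now shows that $z$ comes from the displayed group.
\end{proof}

\section{Convergence without connectivity}\label{sec:conv}

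We turn to the limit of the tower $\{E_n(Z)\}$. We'll use two standard facts about it \cite{AK02}: its $j$th layer is $Z^{\ot j}_{h\Si_j}$, and when $Z$ is $1$-connective the connectivity of $E(Z)\to E_n(Z)$ tends to infinity with $n$. We say that a spectrum is of \emph{finite type} if it is bounded below and its homotopy groups are finitely generated. The cochains of a spectrum or space $T$ are denoted by $k^T$.

\begin{lem}\label{lem:neg}
Let $\{T_n\}$ be a tower of spectra, each bounded below and with finite-dimensional homology groups. If $\colim_nk^{T_n}\simeq0$, then $\lim_nk\ot T_n\simeq0$ and $\lim_nT_n/p\simeq0$. No uniform lower bound is required.
\end{lem}
\begin{proof}
The first limit is the dual of $\colim_nk^{T_n}$. For the second, boundedness below gives $T_n/p\simeq\lim_a\tau_{\leq a}(\bb S/p)\ot T_n$. Exchange the two limits, and use the fact that $\tau_{\leq a}(\bb S/p)$ is a finite extension of shifts of $k$.
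\end{proof}

\begin{prop}\label{prop:torsion}
If $Z$ is bounded below and its homotopy groups are finite $p$-groups, then
\[ \colim_nk^{E_n(Z)}\to k^{E(Z)} \]
is an equivalence.
\end{prop}
\begin{proof}
This holds when $Z$ is $1$-connective, and we argue by descending induction on the connectivity. Let $S^1_\bullet=\Delta^1/\partial\Delta^1$, and let $Z^\bullet$ be the cosimplicial spectrum of pointed maps from $S^1_\bullet$ to $\Si Z$. Then $Z\simeq\Tot Z^\bullet$, and the proposition holds for each $Z^r=(\Si Z)^{\oplus r}$ by induction. It's enough to show that both sides carry $Z\to Z^\bullet$ to a colimit diagram.

The cosimplicial spectrum $(Z^\bullet)^{\ot j}$ consists of pointed maps to $(\Si Z)^{\ot j}$ from the $j$-dimensional simplicial set $(S^1_\bullet)^{\wedge j}$. So $Z^{\ot j}\simeq\Tot_m(Z^\bullet)^{\ot j}$ for $m\geq j$. Homotopy orbits commute with the finite limit $\Tot_m$, and induction over the layers gives $E_n(Z)\simeq\Tot_mE_n(Z^\bullet)$ for all $m\geq n$. Taking cochains and passing to the colimit over $m$, we obtain $k^{E_n(Z)}\simeq|k^{E_n(Z^\bullet)}|$. This deals with the left side.

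For the right side, put $B=\Om^\iy\Si Z$. Its homology groups are finite-dimensional, so the assertion is that
\[ k\ot_{k^B}k\to k^{\Om B} \]
is an equivalence. The algebra $k^B$ is a finite product over the components of $B$, and neither side changes if we pass to the base component. Dwyer's theorem \cite{Dwy74} states that the Eilenberg--Moore spectral sequence for the fiber of a fibration over a connected base converges strongly if the fundamental group of the base acts nilpotently on each homology group of the fiber. It applies to the path fibration of $B$, because $\pi_1B$ is a finite $p$-group.
\end{proof}

\begin{thm}\label{thm:conv}
If $Z$ is of finite type, then both maps
\[ \lim_nE_n(Z)\longrightarrow\lim_{n,m}E_n(Z/p^m)\longleftarrow\lim_mE(Z/p^m) \]
are $p$-adic equivalences. If each term is tensored with $k$ before taking limits, both maps are equivalences.
\end{thm}
\begin{proof}
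For the right hand map, apply Proposition \ref{prop:torsion} to $Z/p^m$, and then Lemma \ref{lem:neg} to the fibers of $E(Z/p^m)\to E_n(Z/p^m)$.

For the left hand map, we have $\colim_mk^{Z/p^m}\simeq k^Z$, and similarly for the $j$th tensor powers. The cochain complexes of these tensor powers are bounded above uniformly in $m$, so the colimit commutes with homotopy fixed points for $\Si_j$. Induction over the layers gives $\colim_mk^{E_n(Z/p^m)}\simeq k^{E_n(Z)}$, and Lemma \ref{lem:neg} applies again.
\end{proof}

\begin{cor}\label{cor:integral}
Let $Z$ be of finite type. Then $E(Z)\to\lim_nE_n(Z)$ is an equivalence if and only if $\pi_0Z=0$ and $\pi_iZ$ is finite for all $i<0$.
\end{cor}
\begin{proof}
Let $\Lambda=\map(\bb S_{\bb Q},-)$. This functor preserves limits, and a map of spectra is an equivalence if it is a $\Lambda$-equivalence and a $p$-adic equivalence for every $p$. For $T$ of finite type,
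\[ \pi_i\Lambda T\cong\mathrm{Ext}(\bb Q,\bb Z)\ot\pi_{i+1}T, \]
where $\mathrm{Ext}(\bb Q,\bb Z)$ is a nonzero rational vector space. Note also that the tower $\{\pi_0(Z/p^m)\}$ is pro-isomorphic to $\{(\pi_0Z)/p^m\}$, since $\pi_{-1}Z$ has bounded torsion.

Suppose that the conditions hold, and let $Z'=\tau_{\geq1}Z$. Since $E(Z)\simeq E(Z')\simeq\lim_nE_n(Z')$, we must show that $\lim_nE_n(Z')\to\lim_nE_n(Z)$ is an equivalence. It is a $\Lambda$-equivalence, because each $E_n(Z')\to E_n(Z)$ is a rational equivalence of spectra of finite type. The space $\Om^\iy(Z'/p^m)$ is the identity component of $\Om^\iy(Z/p^m)$, and the tower of sets of components is pro-trivial. So our map is a $p$-adic equivalence by Theorem \ref{thm:conv}.

Conversely, suppose that the tower converges. Applying $\pi_0(-/p)$ to Theorem \ref{thm:conv} shows that
\[ k[\pi_0Z]\to\lim_mk[(\pi_0Z)/p^m] \]
is an isomorphism. The source is countable, so $\pi_0Z$ is finite, and injectivity makes it a $p$-group. This holds for every $p$, so $\pi_0Z=0$.

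The degree $2$ map of $Z$ acts by $2^j$ on the rational homotopy of the $j$th layer, so the maps $\pi_*E_n(Z)\to\pi_*E_{n-1}(Z)$ are rationally surjective. Therefore $\pi_*\Lambda\lim_nE_n(Z)$ surjects onto $\pi_*\Lambda Z$. But $E(Z)$ is connective, so $\pi_i\Lambda E(Z)=0$ for $i<-1$. It follows that $\pi_iZ$ is finite for $i<0$.
\end{proof}

\section{Synthesis}\label{sec:synth}

It remains to read these results through Glasman's equivalence. For a finite spectrum $X$ with dual $DX$, the functor $N_nX$ is $P_nk[\Map(DX,-)]$. So the Yoneda lemma gives
\begin{equation}\label{eq:hom}
\map_{\Mack(\Fs^{\leq n},\D)}(N_nX,N_nY)\simeq(N_nY)(DX)=A_n(Y\ot DX).
\end{equation}
Under this equivalence, $N_nf$ corresponds to the image of $[f]\in k[\pi_0(Y\ot DX)]$, and passage to first derivatives corresponds to the projection to $k\ot Y\ot DX$.

\begin{thm}\label{thm:main}
The three assertions of Theorem \ref{thm:A} hold. Moreover,
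\[ \lim_n\map(N_nX,N_nY)\simeq\lim_mk[\Map(X,Y/p^m)], \]
and $\pi_0$ of this spectrum is the completed group algebra of $[X,Y]\ot\bb Z_p$.
\end{thm}
\begin{proof}
Put $Z=Y\ot DX$. The functor $\map(X,-)$ is exact, so $P_nk[\Map(X,-)]$ takes the value $A_n(Z)$ at $Y$. Assertion (1) therefore follows from \eqref{eq:hom}, Lemma \ref{lem:yoneda} and Theorem \ref{thm:stable}(1). Assertion (2) is Theorem \ref{thm:stable}(2), since $H_0Z=\mathrm{Hom}(H_*X,H_*Y)$.

For (3), suppose that $N_mX\simeq N_mY$ for all $m$. By (2), for every $s$ some isomorphism $H_*X\to H_*Y$ lifts to $\pi_0(Z/Z_{s+1})$. These groups are finite, so we can choose one isomorphism and a compatible system of lifts of it. Since $\lim_sZ/Z_s\simeq Z^\wedge_p$, we obtain a map $X\to Y^\wedge_p$ inducing an isomorphism on homology, and so $X^\wedge_p\simeq Y^\wedge_p$. Conversely, an equivalence $X^\wedge_p\simeq Y^\wedge_p$ is congruent modulo $p$ to a map $X\to Y$. That map is a homology isomorphism, so it induces an equivalence on every layer of $N_m$.

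The last statement is \eqref{eq:hom} together with Theorem \ref{thm:conv}.
\end{proof}

The table below lists the least degree of a polynomial functor to $\D$ that distinguishes some familiar stable homotopy classes from zero.
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Class} & \textbf{Prime} & \textbf{Adams filtration} & \textbf{Degree} \\ \hline
$p^j$ & any & $j$ & $p^j$ \\ \hline
$\eta,\nu,\sigma$ & $2$ & $1$ & $2$ \\ \hline
$\eta^2,\nu^2,\sigma^2$ & $2$ & $2$ & $4$ \\ \hline
$\mu_{8j+1}$ & $2$ & $4j+1$ & $2^{4j+1}$ \\ \hline
$\alpha_1$ & odd & $1$ & $p$ \\ \hline
$\beta_1$ & odd & $2$ & $p^2$ \\ \hline
\end{tabular}
\end{center}

Since we have characterized the Adams filtration exactly, we also get a constraint on polynomial functors whose target has nothing to do with chain complexes.

\begin{cor}\label{cor:lip}
Let $F:\mb C\to\mb C'$ be an $m$-excisive functor between stable categories, with $m\geq1$. For any $f,g:X\to Y$ in $\mb C$,
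\[ \AF(Ff-Fg)\geq\AF(f-g)-\lfloor\log_pm\rfloor. \]
\end{cor}
\begin{proof}
Let $t=\lfloor\log_pm\rfloor$ and suppose that $\AF(f-g)\geq s>t$. Put $n=p^{s-t-1}$, so that $nm<p^s$. The spectrum-valued functor $\Psi=\map(FX,F-)$ is $m$-excisive, so $\Psi^{\ot j}$ is $jm$-excisive \cite[Corollary 6.1.3.5]{HA}. Considering layers, we see that $A_n\Psi:\mb C\to\D$ is $nm$-excisive.

By Lemma \ref{lem:yoneda} and Theorem \ref{thm:stable}(1) for $\map(X,Y)$, the functor $A_n\Psi$ identifies $f$ and $g$. Evaluating on the class of the identity of $FX$, we find that $[Ff]-[Fg]$ maps to zero in $H_0A_n(\map(FX,FY))$. A second application of Theorem \ref{thm:stable}(1) gives $\AF(Ff-Fg)\geq s-t$.
\end{proof}

Finally, the convergence theorem extends the Mackey functor description to functors that are not polynomial. Recall that the compact objects of $\Fun(\Sp^\omega,\Sp)$ form the thick subcategory generated by the functors $h_W=\Si^\iy_+\Map(W,-)$.

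\begin{cor}
Let $F:\Sp^\omega\to\Sp$ be compact and let $X$ be a finite spectrum. After $p$-completion,
\[ \lim_nP_nF(X)\simeq\lim_mF(X/p^m). \]
If $X$ is $p$-power torsion, then $F(X)\to\lim_nP_nF(X)$ is a $p$-adic equivalence. Consequently, on the thick subcategory generated by the $h_W$ with $W$ a $p$-power torsion finite spectrum, the Taylor tower functor
\[ F\mapsto(P_nF)_n\in\lim_n\Mack(\Fs^{\leq n},\Sp) \]
induces $p$-adic equivalences on all mapping spectra.
\end{cor}
\begin{proof}
The comparison maps are natural and exact in $F$, so for the first two assertions we may take $F=h_W$. Then $P_nF(X)=E_n(X\ot DW)$, and we apply Theorem \ref{thm:conv}, or Proposition \ref{prop:torsion} and Lemma \ref{lem:neg}. For the last assertion we may take the source to be some $h_W$, and the map in question is then $F(W)\to\lim_nP_nF(W)$.
\end{proof}

\begin{rem}
Theorem \ref{thm:stable} concerns the filtration on $H_0$ and the differentials leaving the linear layer in degree zero. In higher degrees, Theorem \ref{thm:unstable} identifies the Goodwillie filtration of $H_*\Map_*(\Si K,X)$ with the one induced by the ideals $J^n$. We have not expressed that filtration in terms of Adams spectral sequences.
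\end{rem}

\end{document}
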